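# Equidistribution of generic points of bounded height on Berkovich spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The equidistribution theorems of Szpiro–Ullmo–Zhang, Chambert-Loir and Yuan concern generic points whose height tends to the height $h(X)$ of the variety. We show that, for almost all generic points, bounded height is enough. In any dimension, for every metric to which Yuan's theorem applies and every $t>h(X)$, almost all generic points of height at most $t$ are equidistributed at every place. The exceptions are exponentially rare. For $t$ close to $h(X)$ our bound leaves only finitely many of them, which is Yuan's theorem. On curves we need no hypothesis on the metric, and the limit measures then depend on $t$.

## 1. Introduction

Let $F$ be a number field and $X$ a geometrically integral projective variety of dimension $d\ge1$ over $F$. Subvarieties are integral and defined over $F$. In particular a *point* is a closed point, that is, a Galois orbit, and $\deg x=[F(x):F]$. For a place $v$ of $F$, let $X_v$ be the Berkovich space of $X\otimes F_v$, and let $\mu_{x,v}$ be the probability measure on $X_v$ defined by the conjugates of $x$. A sequence of points is *generic* if each proper closed subset contains only finitely many of its terms.

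Let $L$ be an ample line bundle with an adelic metric. Its *essential minimum* $e(L)$ is the least value of $\liminf h_L(x_n)$ over generic sequences. Suppose that $(x_n)$ is generic and that $h_L(x_n)\to h_L(X)$. Extending [SUZ] to finite places, Chambert-Loir proved that $\mu_{x_n,v}$ converges to
$$\mu_v=c_1(L)_v^{\,d}/\deg_LX$$
in two cases: when the metric is semipositive and ample at $v$ [CL, Th. 3.1], and when $X$ is a curve and the metric is integrable [CL, Th. 4.2]. Yuan [Yu] proved this for all semipositive metrics. Such sequences then exist exactly when $e(L)=h_L(X)$. Ballaÿ and Sombra [BS] weakened this equality to an approximation condition on the metric, for sequences with $h_L(x_n)\to e(L)$.

All these results require the height to tend to its least possible value, and they fail as soon as it is allowed to stay slightly above it. This suggests the following question. *Fix $t>h_L(X)$. How are the orbits of most generic points of height at most $t$ distributed?*

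Two definitions give the question a meaning. For a set $\Sigma$ of points of bounded height, its *entropies* $\operatorname{ent}^+\Sigma$ and $\operatorname{ent}^-\Sigma$ are the upper and lower limits of
$$n^{-2}\log\#\{x\in\Sigma:\deg x\le n\}\qquad(n\to\infty).$$
We set both equal to $-\infty$ if $\Sigma$ is finite. Thus $\Sigma$ is finite if and only if $\operatorname{ent}^+\Sigma<0$. Genericity is measured by the obstruction index of David and Hindry [DH], defined for a subvariety $Z\subsetneq X$ by
$$\delta(Z)=\min_{Z\subset Y\subsetneq X}\Big(\frac{\deg_LY}{\deg_LX}\Big)^{1/\operatorname{codim}Y}.$$
A sequence of bounded height is generic if and only if $\delta(x_n)\to\infty$ (Lemma 4.4).

Our main result is Theorem 4.1. Let $d\ge2$, let $L$ be semipositive with $e(L)=h_L(X)$, and put $D_k=k^{d-1}\deg_LX$. For every $t>h_L(X)$, the points with $h_L(x)\le t$ and $\delta(x)>k$ have entropy
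$$\big(t-h_L(X)+o(1)\big)/D_k\qquad(k\to\infty).$$
Those among them with $|\mu_{x,v}(f)-\mu_v(f)|\ge\varepsilon$ have entropy at most
$$\big(t-h_L(X)-c\big)/D_k,$$
where $c>0$ depends on $f$ and $\varepsilon$, but not on $t$ or $k$. So almost all generic points of height at most $t$ equidistribute to Chambert-Loir's measure. When $t<h_L(X)+c$ the bound is negative, and we recover Yuan's theorem.

For curves, Theorem 5.1 gives a statement of the same kind for every continuous metric and every $t>e(L)$. Its case of entropy zero contains [CL, Th. 4.2] and the one-dimensional case of [BS].

The proof of Theorem 4.1 has three ingredients. Points of bounded height accumulate on curves. A generic curve either has large height, and then carries few points, or has a measure close to $\mu_v$, by the inequality at the heart of [Yu]. Finally, there exist generic curves whose degree and height are both almost minimal.

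Two limitations should be stated. In Theorem 4.1 the degree tends to infinity before $k$ does, and we give no effective range for $k$. Also, for $d\ge2$ we keep Yuan's hypothesis on the metric, so the theorem does not contain that of [BS]. Example 4.6 shows that this hypothesis cannot simply be dropped.

Several earlier works are close to the counting part of the argument. Chern and Vaaler [CV] counted polynomials of bounded Mahler measure. Following Smith [Sm], Orloski and Sardari [OS] counted algebraic integers with a prescribed archimedean distribution; their exponent, half the logarithmic energy, is the model for our function $q$. Charles [Ch] and Wilms [Wi] showed that most small sections of a fixed arithmetically ample bundle have irreducible, respectively equidistributed, divisors. The possible limits of Galois orbits are described by Szachniewicz [Sz] and, for integral points on curves, by Qu and Yang [QY].

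## 2. Metrics, measures and small sections

### 2.1. Metrics and measures

We use adelic metrics as in [Z2] and [CL], and write tensor products additively. Arithmetic intersection numbers $(M_0\cdots M_j|Y)$ are not divided by $[F:\mathbf Q]$. For $Y$ of dimension $j$,
$$h_L(Y)=\frac{(L^{j+1}|Y)}{(j+1)\deg_LY}.$$

For $f\in C(X_v)$, let $\mathcal O(f)$ be the trivial bundle with its metric modified at $v$ so that $h_{\mathcal O(f)}(x)=\mu_{x,v}(f)$. Let $\mathbf 1$ be the bundle given by the constant function $1$. If $L$ is semipositive, the probability measure attached to $Y$ is
$$\mu_{Y,v}(f)=(L^j\cdot\mathcal O(f)|Y)/\deg_LY,$$
and $\mu_v=\mu_{X,v}$. Two metrics that differ by $\sum\mathcal O(f_v)$ are at *distance* $\sum\|f_v\|_\infty$. If both are semipositive, their heights $h_L(Y)$ differ by at most this distance. A bundle is *nef* if it is semipositive and all points have nonnegative height.

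A *model bundle* is a hermitian line bundle on a projective flat model of $X$ over $\mathfrak o_F$. We call $f$ a *model function* if a nonzero real multiple of $\mathcal O(f)$ is a model bundle. Model functions are dense in $C(X_v)$ [Yu, §3]. A model bundle $\mathcal A$ is *positive* if it is semipositive, its generic fibre $A$ is ample, and $\inf_xh_{\mathcal A}(x)>0$. The norm of a section of $\mathcal A$ is the maximum of its archimedean sup norms.

We use three known results. In the first two, $L$ is ample and semipositive.

**(R1)** [Yu, §3] For a model function $f$ on $X_v$,
$$e(L+s\mathcal O(f))\ge h_L(X)+s\mu_v(f)-O(s^2)\qquad(s\to0).$$

**(R2)** [Ba, Th. 6.6] If $e(L)=h_L(X)$, then $h_L(x)\ge h_L(X)$ for every point $x$.

**(R3)** ([Z1, Th. 4.2]; [M1] for singular $X$) If $\mathcal A$ is positive on $\mathcal X$, then for large $m$ the group $H^0(\mathcal X,m\mathcal A)$ is generated by sections of norm less than $1$.

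Applying (R3) to a slightly rescaled metric gives generators of norm at most $\theta^m$, for some $\theta<1$. Hence, for a fixed prime $p$ and large $m$, every class modulo $p^2$ contains a section of norm at most $1/2$.

### 2.2. Irreducible complete intersections

The next lemma is a form of Eisenstein's criterion.

**Lemma 2.1.** *Let $\mathcal A$ be positive on $\mathcal X$. If $d\ge2$, put $l=d-1$. If $d=1$, assume that $X$ is smooth and put $l=1$. There are a prime $p$ and an integer $m_0$ with the following property. For every large multiple $m$ of $m_0$ there are $s_1,\dots,s_l\in H^0(\mathcal X,m\mathcal A)$, of norm at most $1/2$, such that whenever $s_i'\equiv s_i\pmod{p^2}$, the divisors of the $s'_i$ meet properly on $X$ and their intersection cycle is a subvariety, with multiplicity one.*

*Proof.* We first find a prime $\mathfrak p\mid p$ of $F$, a uniformizer $\varpi\in\mathfrak o_F$ at $\mathfrak p$, and sections $u_0,\dots,u_l$ of some $m_0\mathcal A$ such that:

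- the zero set of $u_1,\dots,u_l$ in $\mathcal X_{\mathfrak p}$ is irreducible of dimension $d-l$, with generic point $\xi$, and $u_0(\xi)\ne0$;
- $\mathcal X$ is regular at $\xi$, and $\varpi,u_1/u_0,\dots,u_{l-1}/u_0$ belong to a regular system of parameters there.

If $d\ge2$, Bertini's theorem gives sections $u_1,\dots,u_l$ that cut out a geometrically integral curve on $X$, transversally at its generic point. Choose $u_0$ not vanishing on this curve. Then almost every $\mathfrak p$ is suitable.

If $d=1$, choose a smooth geometrically connected fibre $\mathcal X_{\mathfrak p}$ and a closed point $\xi$ on it. Since $\operatorname{Pic}^0(\mathcal X_{\mathfrak p})$ is finite, some large multiple of $\mathcal A$ has on this fibre a section vanishing only at $\xi$, and another not vanishing at $\xi$. Both lift to $\mathcal X$, because $H^1$ vanishes on the fibre.

For $m=rm_0$ with $r\ge2$, put
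$$s_1=u_1^r-\varpi u_0^r,\qquad s_i=u_i^r-u_{i-1}u_0^{r-1}\quad(2\le i\le l).$$
Let $s'_i\equiv s_i\pmod{p^2}$, and let $\mathcal Z\subset\mathcal X$ be the zero scheme of the $s'_i$. Its fibre at $\mathfrak p$ is supported on the closure of $\xi$. Modulo $\mathfrak m_\xi^2$, the functions $-s'_i/u_0^r$ are $\varpi,u_1/u_0,\dots,u_{l-1}/u_0$. So $\mathcal Z$ is regular at $\xi$.

The generic fibre $Z$ of $\mathcal Z$ is nonempty, and its components have dimension at least $d-l$. The closure of each component meets $\mathcal X_{\mathfrak p}$ in a set of the same dimension, so it contains $\xi$ and this dimension is $d-l$. As $\mathcal O_{\mathcal Z,\xi}$ is a domain, $Z$ is irreducible and generically reduced. Also $X$ is regular at the generic point of $Z$, so the multiplicity is one. The partial intersections are proper because $A$ is ample.

Finally, (R3) lets us replace each $s_i$ by a congruent section of norm at most $1/2$. ∎

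## 3. Counting points

### 3.1. Nef divisors on a curve

In Propositions 3.1 and 3.2, $X$ is a smooth curve, and we work with adelic $\mathbf R$-divisors with continuous Green functions [M2]. Such a divisor is *effective* if its coefficients and its Green functions are nonnegative. Let $\widehat H^0(D)$ consist of $0$ and the rational functions $\varphi$ such that $D+\widehat{\operatorname{div}}\,\varphi$ is effective. Put
$$\widehat{\operatorname{vol}}(D)=\limsup_n 2n^{-2}\log\#\widehat H^0(nD).$$

The product $M\cdot N$ is defined as soon as one factor is integrable. We use the following standard facts [M2].

- *Hodge index theorem.* If $M$ is integrable of degree $0$, then $\|M\|^2:=-M^2\ge0$.
- If $N$ is nef, then $\widehat{\operatorname{vol}}(N)=N^2\ge 0$, and $N\cdot E\ge0$ for every pseudo-effective $E$.
- The volume is continuous on finite-dimensional spaces of divisors.
- *Hilbert–Samuel formula.* If $\mathcal A$ is positive, then $\log\#\widehat H^0(m\mathcal A)\sim m^2\mathcal A^2/2$.

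Let $\mathcal N$ be the convex set of nef divisors of degree $1$, and put $q(N)=N^2/2$. For integrable $N$ and $B$ of degree $1$,
$$q(N)=N\cdot B-q(B)-\tfrac12\|N-B\|^2.\tag{1}$$

**Proposition 3.1.** *Let $\Sigma$ be an infinite set of points of bounded height, let $L_1,\dots,L_r$ be adelic $\mathbf R$-divisors, and let $\eta>0$. There are $N\in\mathcal N$ and $x\in\Sigma$ such that*
$$q(N)\ge\operatorname{ent}^+\Sigma-\eta,\qquad|N\cdot L_i-h_{L_i}(x)|\le\eta\quad(1\le i\le r).$$

*Proof.* We may enlarge the list so that $\deg L_1>0$. By uniform approximation, we may assume that the $L_i$ come from a regular model $\mathcal X$ and have smooth metrics.

*An arithmetic divisor attached to each point.* We use the heat kernel, as in Elkies's estimate [La, Ch. VI]. At each archimedean place choose an area form $\nu$ of mass $1$, compatibly with complex conjugation. Let $p_s(y,z)$ be the heat kernel of $u\mapsto dd^cu/\nu$. For $\tau>0$, the function $g_y=\int_0^\tau p_s(y,\cdot)\,ds$ satisfies
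$$g_y\ge0,\qquad dd^cg_y+\delta_y=p_\tau(y,\cdot)\,\nu,\qquad\int g_y\,\nu=\tau .$$
For $x\in\Sigma$ of degree $n$, let $\bar x$ be the closure of $x$ in $\mathcal X$, with Green function the sum of the $g_y$ over the conjugates $y$ of $x$. It is effective and semipositive, and
$$\bar x\cdot L_i/n=h_{L_i}(x)+O(\tau).$$
Fix $\tau$ so that these errors are at most $\eta/2$. The curvature of $\bar x$ is then $O(n)\nu$.

*Compactness.* The group $\operatorname{Pic}(\mathcal X)$ is finitely generated. By Zariski's lemma and the finiteness of the class group, an element of $\operatorname{Pic}(\mathcal X)\otimes\mathbf R$ is determined by its restriction to $X$ and its degrees on vertical curves.

The degrees of $\bar x$ on vertical curves lie in $[0,n]$. If $B$ is a fixed $\mathbf Q$-divisor of degree $1$ on $X$, then $x-nB$ is a sum of $n$ classes of bounded Néron–Tate norm. So the class of $\bar x$ in $\operatorname{Pic}(\mathcal X)\otimes\mathbf R$ is $O(n)$. Choosing model divisors $G_1,\dots,G_b$ that generate $\operatorname{Pic}(\mathcal X)$, we can write
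$$\bar x=D_x+\widehat{\operatorname{div}}\,\varphi_x,\qquad D_x=\sum_ja_jG_j+(0,u_x).$$
Here the $a_j$ are integers of size $O(n)$, and $u_x$ is a smooth function at the archimedean places.

We have $dd^cu_x=O(n)\nu$. So at each place, $u_x/n$ minus its mean stays in a compact set for the uniform norm. After multiplying $\varphi_x$ by a unit, the means of $u_x$ at the various places differ by $O(1)$, by Dirichlet's theorem. They are $O(n)$, because $\bar x\cdot L_1=O(n)$ and $\deg L_1>0$. Hence the $D_x/\deg x$ lie in a compact subset of $\mathbf R^b\times C^0$.

Let $\Omega$ be the compact set of their limits along sequences of distinct points of $\Sigma$. Each $N\in\Omega$ is semipositive of degree $1$. It is nef, because $h_{\bar x}(y)\ge0$ for $y\ne x$. By construction, there is some $x\in\Sigma$ with $|N\cdot L_i-h_{L_i}(x)|\le\eta$ for all $i$.

*Counting.* Choose a model divisor $E$ such that all the $E\pm G_j$ are effective and the archimedean Green functions of $E$ are at least $1$. For $N\in\Omega$, choose $s_N>0$ with
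$$\widehat{\operatorname{vol}}(N+s_NE)\le N^2+2\eta .$$
The divisors $D$ for which $N+s_NE-D$ is effective form a neighbourhood of $N$. Finitely many such neighbourhoods contain $D_x/\deg x$ for all but finitely many $x\in\Sigma$.

If $D_x/n$ lies in the neighbourhood of $N$, then $\varphi_x\in\widehat H^0(n(N+s_NE))$. The point $x$ is determined by $\varphi_x$ and by $(a_j)$, which takes $O(n^b)$ values. Hence $\operatorname{ent}^+\Sigma\le q(N)+\eta$ for one of these finitely many $N$. ∎

**Proposition 3.2.** *Let $N\in\mathcal N$, let $L_1,\dots,L_r$ be adelic $\mathbf R$-divisors with $\deg L_1>0$, and let $\eta>0$. Then*
$$\operatorname{ent}^-\{x:|h_{L_i}(x)-N\cdot L_i|\le\eta\text{ for all }i\}\ge q(N).$$
*In particular, this set is infinite.*

*Proof.* Approximate $N$ uniformly by a semipositive model $\mathbf R$-divisor. Add a small constant and a small multiple of an arithmetically ample divisor $H$ on the same model. The real coefficients can now be replaced by nearby rational ones, since $cH\pm G$ is nef for every model divisor $G$ on this model and large $c$. These operations change $q(N)$ and the $N\cdot L_i$ as little as we wish. So we may assume that $N=\mathcal A/\deg A$ with $\mathcal A$ positive. Then $q(N)>0$.

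Take $p$, $m$ and $s_1$ as in Lemma 2.1, and put $n=m\deg A$. Consider the sections $s_1+p^2s$, where $s\in H^0(\mathcal X,m\mathcal A)$ has norm at most $1/(2p^2)$. Multiplication by a fixed section of very small norm, together with the Hilbert–Samuel formula, shows that there are at least $\exp(q(N)n^2-o(n^2))$ of them. Each has norm at most $1$, and its divisor on $X$ is a point $x$ of degree $n$. Intersecting its arithmetic divisor with $\mathcal A$ gives $h_N(x)\le N^2$.

The same intersection shows that every nonzero integral section of $m\mathcal A$ has norm at least $e^{-O(m)}$. The sections that define a given $x$ lie in a lattice of rank $[F:\mathbf Q]$, so at most $e^{O(m)}$ of them have norm at most $1$. Hence $\Sigma_0=\{h_N\le N^2\}$ satisfies $\operatorname{ent}^-\Sigma_0\ge q(N)$.

Let $\Sigma'\subset\Sigma_0$ be the set of points that violate one of the required inequalities. It remains to show that $\operatorname{ent}^+\Sigma'<q(N)$. Otherwise Proposition 3.1 gives, for each $\kappa>0$, some $N_\kappa\in\mathcal N$ with
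$$q(N_\kappa)\ge q(N)-\kappa,\qquad(N_\kappa-N)\cdot N\le\kappa,\qquad\max_i|(N_\kappa-N)\cdot L_i|\ge\eta-\kappa .$$
By (1),
$$q(N_\kappa)-q(N)=(N_\kappa-N)\cdot N-\tfrac12\|N_\kappa-N\|^2 .$$
So $|(N_\kappa-N)\cdot N|\le\kappa$ and $\|N_\kappa-N\|^2\le4\kappa$. Write an integrable $M$ as $(\deg M)N$ plus a divisor of degree $0$. The Cauchy–Schwarz inequality gives $(N_\kappa-N)\cdot M\to0$ as $\kappa\to0$. By uniform approximation this also holds for $M=L_i$, which is a contradiction. ∎

We now return to a variety $X$ of any dimension.

**Corollary 3.3.** *Let $C\subset X$ be a curve.*

a) *If $M$ is integrable and $\deg_MC>0$, then for all real $t$,*
$$\operatorname{ent}^+\{x\in C:h_M(x)\le t\}\le\frac{t-h_M(C)}{\deg_MC}.$$

b) *Let $L$ be ample and nef, and let $f\in C(X_v)$, $a\ge0$ and $\eta>0$. The set of $x\in C$ such that*
$$|h_L(x)-2h_L(C)-a|\le\eta,\qquad|\mu_{x,v}(f)-\mu_{C,v}(f)|\le\eta$$
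*is infinite, and its lower entropy is at least $(h_L(C)+a)/\deg_LC$.*

*Proof.* Replace $C$ by its normalization and $F$ by the field of constants of the latter, of degree $r$ over $F$. Degrees are divided by $r$, while heights are multiplied by $r$ and entropies by $r^2$. So the assertions are unchanged.

Part a) follows from Proposition 3.1 and (1) with $B=M/\deg M$. Part b) is Proposition 3.2 for $N=(L+a\mathbf 1)/\deg L$. ∎

Part a) is a counting form of the fundamental inequality [CL, Prop. 4.1], which is the case $t<h_M(C)$.

### 3.2. Accumulation on curves

**Lemma 3.4.** *Let $V$ be a finite-dimensional $F$-space of sections of a line bundle on $X$. As $x$ runs through a set of bounded height, the subspace $V_x$ of sections vanishing at $x$ takes finitely many values.*

*Proof.* Over $\bar F$, the subspace $V_x$ is defined by evaluation at the conjugates of $x$, and at most $\dim V$ of these linear forms are needed. They have bounded height. So $V_x$ is an $F$-rational point of bounded height on a Grassmannian, and Northcott's theorem applies. ∎

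**Proposition 3.5.** *Let $\Sigma$ be a set of points of $X$ of bounded height, and let $\eta>0$. There is a closed subset $Y$ of dimension at most $1$ such that $\operatorname{ent}^+(\Sigma\setminus Y)\le\eta$.*

*Proof.* Embed $X$ in a projective space and use affine charts. Replacing $F$ by $\mathbf Q$ changes degrees by a bounded factor. So it is enough to treat the points $z\in\bar{\mathbf Q}^r$ whose coordinates have absolute logarithmic height at most $T$.

Suppose first that $r=2$ and $\deg z\le n$. If $ab\ge2n$, Siegel's lemma [BG, Th. 2.9.19] gives a nonzero integer polynomial that vanishes at $z$, has partial degrees less than $a$ and $b$, and has coefficients at most $ab\,e^{(a+b)T}$ in absolute value.

Take $a=b=\lceil\sqrt{2n}\,\rceil$ and pass to an irreducible factor $P$ vanishing at $z$. There are $\exp(O(n^{3/2}))$ possibilities for $P$. Next fix a large integer $b$ and take $a=\lceil2n/b\rceil$. This gives a polynomial $Q$ of degree less than $b$ in the second variable. Exchanging the variables gives another polynomial $Q'$. There are at most $\exp(4Tn^2/b+o(n^2))$ possibilities for each.

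If $P$ fails to divide $Q$ or $Q'$, Bézout's theorem leaves $n^{O(1)}$ possibilities for $z$. These points have entropy at most $4T/b$. Otherwise both partial degrees of $P$ are less than $b$, and Lemma 3.4 places $z$ on a fixed finite union of curves $Y_0$. This settles the case $r=2$.

For general $r$, consider the pairs of degree at most $n$ and height at most $T$ outside $Y_0$. Let $B_n$ consist of their first coordinates, together with the finitely many abscissas of vertical lines in $Y_0$. Then $\#B_n\le\exp(4Tn^2/b+o(n^2))$.

At most $(\#B_n)^r$ points have all their coordinates in $B_n$. If $z_i\notin B_n$, then every pair $(z_i,z_j)$ lies on a non-vertical component of $Y_0$. These conditions define a fixed algebraic set which is quasi-finite over the $i$-th axis, so has dimension at most $1$. It remains to take $b$ large. ∎

## 4. Equidistribution: the case of arbitrary dimension

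In this section $d\ge2$. Put
$$X_k(t)=\{x:h_L(x)\le t,\ \delta(x)>k\},\qquad D_k=k^{d-1}\deg_LX.$$

**Theorem 4.1.** *Let $L$ be an ample line bundle on $X$ with a semipositive adelic metric such that $e(L)=h_L(X)$.*

a) *For every $t>h_L(X)$,*
$$\lim_{k\to\infty}D_k\operatorname{ent}^-X_k(t)=\lim_{k\to\infty}D_k\operatorname{ent}^+X_k(t)=t-h_L(X).$$

b) *Let $v$ be any place, $f\in C(X_v)$ and $\varepsilon>0$. There are $c>0$ and $k_0$ such that, for all $k\ge k_0$ and all real $t$,*
$$D_k\operatorname{ent}^+\{x\in X_k(t):|\mu_{x,v}(f)-\mu_v(f)|\ge\varepsilon\}\le t-h_L(X)-c .$$
*For a fixed model function $f$, one can take $c$ proportional to $\varepsilon^2$.*

Fix $t>h_L(X)$ and a large $k$. Among the points of $X_k(t)$ of degree at most $n$, the proportion of exceptional ones is then at most $\exp(-cn^2/2D_k)$ for large $n$.

If instead $t<h_L(X)+c$, part b) says that the exceptional set is finite. By Lemma 4.4 below, a generic sequence with $h_L(x_n)\to h_L(X)$ eventually lies in $X_k(t)$. So the theorem contains [Yu, Th. 3.1] and [CL, Th. 3.1].

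**Corollary 4.2.** *Fix $t>h_L(X)$, and let the integers $k_n$ tend to infinity slowly enough. Choose $x_n$ uniformly at random among the points of $X_{k_n}(t)$ of degree at most $n$. Almost surely, $(x_n)$ is generic, $h_L(x_n)\to t$, and $\mu_{x_n,v}\to\mu_v$ at every place $v$.*

*Proof.* Choose a sequence $(v_i,f_i)$ that contains a dense subset of each $C(X_v)$. Say that $x$ *fails test $j$* if $h_L(x)\le t-1/j$, or if $|\mu_{x,v_i}(f_i)-\mu_{v_i}(f_i)|\ge1/j$ for some $i\le j$.

By the theorem there are integers $j(k)\to\infty$ and $n(k)$ such that, for large $k$ and $n\ge n(k)$, a point of $X_k(t)$ of degree at most $n$ fails test $j(k)$ with probability at most $n^{-2}$. If $k_n\to\infty$ and $n\ge n(k_n)$, the Borel–Cantelli lemma applies. ∎

**Example 4.3.** The theorem applies to the Weil height on $\mathbf P^d$, to Néron–Tate heights, and to the canonical height of any polarized endomorphism. In all these cases $h_L(X)=0$. On an abelian variety, for every $t>0$, almost all generic points of Néron–Tate height at most $t$ thus equidistribute to the Haar measure at archimedean places. At a place of good reduction they equidistribute to the Dirac mass above the generic point of the special fibre.

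One cannot replace "almost all" by "all". Over $\mathbf Q$, take $(1:2^{1/j}\zeta_1:\zeta_2:\dots:\zeta_d)$, where $(\zeta_1,\dots,\zeta_d)$ runs through a generic sequence of torsion points. These points have Weil height $(\log2)/j$, and their complex conjugates stay away from the unit torus.

The proof of Theorem 4.1 needs two more lemmas. Subtracting a constant from $L$, we assume that $h_L(X)=0$. By (R2), $L$ is then nef, so $h_L(C)\ge0$ for every curve $C$. We write $h$ and $\deg$ for $h_L$ and $\deg_L$.

**Lemma 4.4.** a) *A sequence of points of bounded height is generic if and only if $\delta(x_n)\to\infty$.*

b) *If $C$ is a curve with $\delta(C)>k$, then $\deg C>D_k$, and $\delta(x)>k$ for all $x\in C$ of large enough degree.*

*Proof.* a) The index is bounded on each proper closed subset, so $\delta(x_n)\to\infty$ implies genericity.

Conversely, a point with $\delta(x)\le k$ lies on a proper subvariety of bounded degree. It therefore lies on the divisor of a nonzero section of $mL$, where $m$ depends only on $k$. By Lemma 3.4, all such points of bounded height lie on finitely many divisors.

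b) The first assertion is the case $Y=C$ of the definition. If $x\in C$ and $\delta(x)\le k$, then $x$ lies on a subvariety $Y$ of bounded degree that does not contain $C$. Bézout's theorem bounds $\deg x$. ∎

**Lemma 4.5.** *Let $\eta>0$. There is an integer $m_1$ such that, for every large multiple $m$ of $m_1$, there is a curve $C\subset X$ with*
$$\deg C=m^{d-1}\deg X,\qquad\delta(C)\ge m,\qquad h(C)\le\eta .$$

*Proof.* Put $\eta'=2\eta/(d+3)$. Since $L$ is nef, there is a positive model bundle $\mathcal A$, with generic fibre $aL$, such that $\mathcal A/a$ is at distance at most $\eta'$ from $L$. Apply Lemma 2.1 and put $m_1=am_0$. We get sections $s_1,\dots,s_{d-1}$ of $(m/a)\mathcal A$, of norm at most $1$, whose intersection cycle on $X$ is a curve $C$. Its degree is $m^{d-1}\deg X$.

The sections are integral and of norm at most $1$, and $\mathcal A$ is semipositive. So the induction formula for heights gives
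$$(\mathcal A^2|C)\le(m/a)^{d-1}(\mathcal A^{d+1}|X).$$
This means that $h_{\mathcal A}(C)\le\frac{d+1}2h_{\mathcal A}(X)$. Hence $h(C)\le\frac{d+1}2\eta'+\eta'=\eta$.

Let $Y\supset C$ be a subvariety of codimension $j$, with $1\le j\le d-1$. The common zero set of the $s_i$ is $C$. So $d-1-j$ general linear combinations of them cut $Y$ properly, in an effective $1$-cycle that contains $C$. Thus $m^{d-1-j}\deg Y\ge\deg C$, that is, $\deg Y\ge m^j\deg X$. ∎

*Proof of Theorem 4.1.* A curve that meets $X_k(t)$ has index greater than $k$. So Proposition 3.5 gives, for every $\Sigma\subset X_k(t)$,
$$\operatorname{ent}^+\Sigma\le\max\Big(0,\ \sup_{\delta(C)>k}\operatorname{ent}^+(\Sigma\cap C)\Big).\tag{2}$$

a) The curves in (2) satisfy $\deg C>D_k$ and $h(C)\ge0$. Corollary 3.3 a) therefore gives $D_k\operatorname{ent}^+X_k(t)\le t$.

For the lower bound, let $0<\eta<t/3$. For large $k$, apply Lemma 4.5 with $k<m\le k+m_1$. The resulting curve satisfies
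$$\delta(C)>k,\qquad h(C)\le\eta,\qquad\deg C=(1+o(1))D_k.$$
By Corollary 3.3 b) with $a=t-3\eta$, its points of height at most $t$ have lower entropy at least $(t-3\eta)/\deg C$. By Lemma 4.4 b), all but finitely many of them lie in $X_k(t)$. Let $k\to\infty$ and then $\eta\to0$.

b) By density we may assume that $f$ is a model function. Subtract the constant $\mu_v(f)$ from it, so that $\mu_v(f)=0$. There is $b>0$ such that, for all real $s$ and all curves $C$,
$$e(L+s\mathcal O(f))\ge-bs^2,\qquad(\mathcal O(f)^2|C)\ge-2b\deg C.\tag{3}$$
The first inequality follows from (R1) for small $|s|$, and from $e(L+s\mathcal O(f))\ge-|s|\,\|f\|_\infty$ for the other values of $s$. For the second, write $\mathcal O(f)=M_1-M_2$ with $M_1$ and $M_2$ semipositive. Then
$$|(\mathcal O(f)^2|C)|\le\|f\|_\infty(\deg_{M_1}C+\deg_{M_2}C)=O(\deg C).$$

Put $s=\varepsilon/6b$ and $c=\varepsilon^2/24b$. There is $k_0$ such that
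$$h(x)-s|\mu_{x,v}(f)|\ge-2bs^2\qquad\text{whenever }\delta(x)>k_0.\tag{4}$$
Otherwise a generic sequence would contradict (3) for $s$ or for $-s$.

Let $k\ge k_0$, and let $\Sigma$ be the set in b). By (4), its points have height at least $s\varepsilon-2bs^2=\varepsilon^2/9b>c$. So $\Sigma$ is empty if $t\le c$, and we may assume that $t>c$.

Let $C$ be a curve with $\delta(C)>k$. Corollary 3.3 b), with $a=0$, gives a sequence of distinct points of $C$ along which $h(x)\to2h(C)$ and $\mu_{x,v}(f)\to\mu_{C,v}(f)$. By Lemma 4.4 b), inequality (4) applies to all but finitely many of them. Hence
$$s|\mu_{C,v}(f)|\le2h(C)+2bs^2 .$$
Put $M_\pm=L\pm s\mathcal O(f)$. Using (3), we obtain
$$h_{M_\pm}(C)=h(C)\pm s\mu_{C,v}(f)+\frac{s^2(\mathcal O(f)^2|C)}{2\deg C}\ge-h(C)-3bs^2 .$$

Every point of $\Sigma$ satisfies $h_{M_+}\le t-s\varepsilon$ or $h_{M_-}\le t-s\varepsilon$. Apply Corollary 3.3 a) to $L$ and to $M_\pm$, and bound the minimum of the two estimates by their mean:
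$$\deg C\cdot\operatorname{ent}^+(\Sigma\cap C)\le\min\big(t-h(C),\ t-s\varepsilon+h(C)+3bs^2\big)\le t-\frac{s\varepsilon-3bs^2}2=t-c .$$
Since $t>c$ and $\deg C>D_k$, the assertion follows from (2). ∎

**Example 4.6.** Without the hypothesis $e(L)=h_L(X)$, there may be no measure for which the exceptional points have smaller entropy than $X_k(t)$.

On $\mathbf P^2_{\mathbf Q}$, give $L=\mathcal O(1)$ the standard metrics at the finite places, and at infinity the metric defined by $\max(2|x_0|,|x_1|,|x_2|)$. This bundle is nef, with $h_L(X)=\frac13\log2$ and $e(L)=\log2$.

Let $C$ be a curve of degree $m\ge2$, with primitive affine equation $P(x,y)=0$. The induction formula shows that $2m\,h_L(C)$ is the mean of $\log|P|$ on $|x|=|y|=2$. By Jensen's formula this mean is at least $m\log2$ plus the logarithmic Mahler measure of the leading form of $P$. So $h_L(C)\ge\frac12\log2$. For an integer $k\ge1$ and $t>\log2$, inequality (2) and Corollary 3.3 a) give
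$$\operatorname{ent}^+X_k(t)\le\frac{t-\frac12\log2}{k+1}.$$

The curves $y=x^{k+1}$ and $x=y^{k+1}$ have height exactly $\frac12\log2$. By Corollary 3.3 b), each of them attains this entropy with points whose measures are close to its own. These two measures are carried by $(|x|,|y|)=(2^{1/(k+1)},2)$ and by $(2,2^{1/(k+1)})$. The function
$$f=\frac{|x_1|-|x_2|}{|x_0|+|x_1|+|x_2|}$$
tends to $-1/4$ on the first set and to $1/4$ on the second. So for any measure $\mu$ and all large $k$, the points with $|\mu_{x,\infty}(f)-\mu(f)|\ge1/5$ have full entropy.

## 5. Equidistribution: the case of curves

Let $X$ be a smooth curve and $L$ an adelic $\mathbf R$-divisor of positive degree, with arbitrary continuous metrics. Write $e=e(L)$, and $\|f\|=\|\mathcal O(f)\|$ for a model function $f$. For $t>e$, put
$$\mathcal N_t=\{N\in\mathcal N:N\cdot L\le t\},\qquad S(t)=\sup_{N\in\mathcal N_t}q(N).$$

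**Theorem 5.1.** *The function $S$ is finite, positive and continuous on $(e,\infty)$, and has a limit $S(e)\ge0$ at $e$. For every place $v$ there are probability measures $\mu_{t,v}$ on $X_v$, weakly continuous in $t\in[e,\infty)$, with the following property. For all $t>e$, all model functions $f$ and all $\varepsilon>0$, the set $\{h_L\le t\}$ has both entropies equal to $S(t)$, and*
$$\operatorname{ent}^+\{x:h_L(x)\le t,\ |\mu_{x,v}(f)-\mu_{t,v}(f)|\ge\varepsilon\}\le S(t)-\frac{\varepsilon^2}{2\|f\|^2}.$$

*Proof.* For $t>e$, the set $\mathcal N_t$ is nonempty by Proposition 3.1. The number $S(t)$ is finite by (1), applied with an integrable $B$ uniformly close to $L/\deg L$. Adding multiples of $\mathbf 1$ to $N$ shows that $S$ is strictly increasing, and hence positive. For $N,N'\in\mathcal N$ and $0<a<1$,
$$q\big((1-a)N'+aN\big)=(1-a)q(N')+aq(N)+\tfrac12a(1-a)\|N-N'\|^2.\tag{5}$$
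So $S$ is concave, and therefore continuous. Propositions 3.1 and 3.2 now give $\operatorname{ent}^\pm\{h_L\le t\}=S(t)$.

Choose $N_j\in\mathcal N_t$ with $q(N_j)\to S(t)$, and let $N\in\mathcal N_t$. Take $N'=N_j$ in (5), let $j\to\infty$, divide by $a$, and let $a\to0$. This gives
$$\limsup_j\|N-N_j\|^2\le2\big(S(t)-q(N)\big).$$
In particular $(N_j)$ is a Cauchy sequence. So the probability measures $c_1(N_j)_v$ converge weakly to a measure $\mu_{t,v}$, and
$$|N\cdot\mathcal O(f)-\mu_{t,v}(f)|^2\le2\|f\|^2\big(S(t)-q(N)\big)\qquad(N\in\mathcal N_t).\tag{6}$$
For $e<t'<t$ it follows that
$$|\mu_{t',v}(f)-\mu_{t,v}(f)|^2\le2\|f\|^2\big(S(t)-S(t')\big).$$
This proves continuity in $t$, and it defines $\mu_{e,v}$ as the limit at $e$.

Suppose that the exceptional set $\Sigma$ is infinite. For $\eta>0$, Proposition 3.1 gives $N\in\mathcal N_{t+\eta}$ with
$$q(N)\ge\operatorname{ent}^+\Sigma-\eta,\qquad|N\cdot\mathcal O(f)-\mu_{t,v}(f)|\ge\varepsilon-\eta .$$
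Apply (6) at $t+\eta$ and let $\eta\to0$. We get $\varepsilon^2\le2\|f\|^2(S(t)-\operatorname{ent}^+\Sigma)$, as required. ∎

**Corollary 5.2.** *For every sequence of distinct points with $h_L(x_n)\to e$, and every model function $f$,*
$$\limsup_n|\mu_{x_n,v}(f)-\mu_{e,v}(f)|\le\|f\|\sqrt{2S(e)} .$$

*Proof.* If $\varepsilon$ exceeds the right side, the bound in Theorem 5.1 is negative for $t$ close to $e$. The exceptional set is then finite, and $\mu_{t,v}\to\mu_{e,v}$ as $t\to e$. ∎

The known theorems on curves fall under the case $S(e)=0$. If $L$ is integrable, (1) with $B=L/\deg L$ gives
$$q(N)+\tfrac12\|N-B\|^2\le\frac{t-h_L(X)}{\deg L}\qquad(N\in\mathcal N_t).\tag{7}$$
So $e=h_L(X)$ forces $S(e)=0$ and $\mu_{e,v}=\mu_v$. This is [CL, Th. 4.2].

The hypothesis of [BS] is that there are semipositive $Q$ of positive degree, with $L-Q$ pseudo-effective, for which $(e-\inf h_Q)/\deg Q$ is arbitrarily small. For such a $Q$, apply (1) with the nef divisor $B=(Q-(\inf h_Q)\mathbf 1)/\deg Q$. This gives $S(t)\le(t-\inf h_Q)/\deg Q$, so again $S(e)=0$.

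**Example 5.3.** Let $L$ be semipositive, and let $t>e$ satisfy $t\ge2h_L(X)-\inf h_L$. Then
$$N=\frac{L+(t-2h_L(X))\mathbf 1}{\deg L}$$
lies in $\mathcal N_t$ and gives equality in (7). So $\mu_{t,v}=\mu_v$: above this level, almost all points equidistribute to Chambert-Loir's measure, even if $e>h_L(X)$.

For instance, on $\mathbf P^1_{\mathbf Q}$ take the divisor $[\infty]$, with Green function $\log^+(|z|/2)$ at infinity and the standard ones elsewhere. Then $e=0$ and $S(t)=t+\frac12\log2$. For every $t>0$, almost all points of height at most $t$ equidistribute on $|z|=2$. The roots of unity have height $0$ and do not.

**Example 5.4.** Below that level the measure can depend on $t$. Take the Fubini–Study height on $\mathbf P^1_{\mathbf Q}$, for which $e=\frac12\log2$. Put
$$\theta(u)=-\tfrac12\big(u\log u+(1-u)\log(1-u)\big).$$
The archimedean Green function of $L=[\infty]$ is $\max_{0\le u\le1}(u\log|z|+\theta(u))$. The maximum is attained at $u=|z|^2/(1+|z|^2)$.

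For $0<a<1/2$, give the divisor $P=(1-a)[\infty]-a[0]$ the Green functions
$$\max_{a\le u\le1-a}\big(u\log|z|_v+\theta_v(u)\big),\qquad\theta_\infty=\theta-\theta(a),\quad\theta_p=0 .$$
Then $P$ is nef and has height zero at $0$ and $\infty$. The divisor $E=L-\theta(a)\mathbf 1-P$ is effective, and its Green functions vanish on the supports of the measures $c_1(P)_v$. So $P\cdot E=0$; this is a Zariski decomposition in the sense of [M2].

Put $B=P/(1-2a)$ and
$$t=B\cdot L=-\frac1{2(1-2a)}\int_a^{1-a}\log u\,du .$$
Every $N\in\mathcal N_t$ satisfies $N\cdot P\le t-\theta(a)=B\cdot P$. By (1), $q(N)\le q(B)$. Hence $\mu_{t,\infty}$ is the normalized spherical measure on the band
$$a\le\frac{|z|^2}{1+|z|^2}\le1-a .$$
As $t$ increases from $\frac12\log2$ to $\frac12$, this band widens from the equator to the whole sphere.
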